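\documentclass{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[bbgreekl]{mathbbol}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbO}{\mathbb{O}}
\newcommand{\bbk}{\mathbb{k}}
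\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ch}{\mathsf{ch}}
\newcommand{\RG}{\mathrm{R}\Gamma_c}
\newcommand{\Lotimes}{\otimes^{\mathrm{L}}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Positivity of Lusztig induction for Brauer characters]{Positivity of Lusztig induction for Brauer characters of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lusztig induction from a $d$-split Levi subgroup of a finite reductive group sends $\ell$-modular Brauer characters to Brauer characters, up to a global sign. Here $d$ is the order of $q$ modulo $\ell$, the prime $\ell$ is coprime to the order of the Weyl group extended by the graph automorphism, and the $\ell$-part of $\Phi_d(q)$ exceeds an explicit bound. As a consequence, the decomposition matrix of any Lusztig series factors through that of the centraliser of the $\ell$-part of its semisimple parameter.
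\end{abstract}

\maketitle

\section*{Introduction}

Let $G=\bfG(\bbF_q)$ be a finite reductive group and let $\ell$ be a prime not dividing $q$. The $\ell$-modular decomposition matrix of $G$ is usually approached by induction on the rank. The inductive step relies on Harish-Chandra induction, which is exact and therefore takes Brauer characters to Brauer characters. It only reaches split Levi subgroups. The $\ell$-local structure of $G$ is governed by other subgroups, the $d$-split Levi subgroups, where $d$ is the order of $q$ modulo $\ell$ \cite{BMM93}. For these one has Lusztig induction $R_L^G$, which is an alternating sum of cohomology groups and produces only virtual characters.

\smallskip

The effect of this is visible in the Jordan decomposition. The irreducible characters of $G$ fall into series $\cE(G,s)$ labeled by semisimple elements $s=s_\ell s_{\ell'}$ of the dual group, and the two factors of $s$ are understood to very different extents.
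\begin{itemize}
\item \emph{(the $\ell'$-part)} If $L$ is dual to a Levi subgroup containing the centraliser of $s_{\ell'}$, then Lusztig induction is a Morita equivalence between the relevant blocks. This was conjectured by Brou\'e \cite{Bro90} and proved by Bonnaf\'e--Rouquier \cite{BR03}, see also \cite{BDR17}.
\item \emph{(the $\ell$-part)} If $L$ is dual to the centraliser of $s_\ell$, then Lusztig induction is a signed bijection on the \emph{ordinary} characters of the series, but no equivalence of blocks lies behind it. For general linear groups the decomposition numbers on the two sides are related by the work of Dipper--James \cite{DiJa89}, see also \cite{BDK01}. In other types, what has been used is that $\pm R_L^G(\lambda)$ reduces to a Brauer character when $\lambda$ is an ordinary character \cite[Lem.~1.13]{DuMa20}.
\end{itemize}
This last fact is the standard source of lower bounds for decomposition numbers, from $\mathrm{SU}_3(q)$ \cite{Ge90} to the two entries equal to $2$ in the matrix of Dudas--Norton \cite{DuNo21}. It makes no use of the decomposition matrix of $L$. We show that it holds for all Brauer characters of $L$, whether or not they lift to characteristic zero.

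\smallskip

Let $W$ be the Weyl group of $\bfG$, let $N$ be the number of positive roots, and let $\phi$ be the automorphism of finite order by which the Frobenius twists the root datum. We write $\varepsilon_{\bfG}=(-1)^{\bbF_q\text{-rank}(\bfG)}$.

\smallskip
\noindent\textbf{Main Theorem.} (Theorems \ref{thm:positivity} and \ref{thm:jordan}, Corollary \ref{cor:dsplit})
\emph{Let $\bfG$ be a connected reductive group over $\bbF_q$. Assume that $\ell$ does not divide $q\,|W\langle\phi\rangle|$ and that $\Phi_d(q)_\ell>2N^2$. Let $\bfL$ be a $d$-split Levi subgroup of $\bfG$.}
\begin{itemize}
\item[(a)] \emph{The map $\varepsilon_\bfG\varepsilon_\bfL R_L^G$ sends Brauer characters of $L$ to Brauer characters of $G$.}
\item[(b)] \emph{The map $\varepsilon_\bfG\varepsilon_\bfL\,{}^*R_L^G$ sends projective characters of $G$ to projective characters of $L$.}
\item[(c)] \emph{If $\bfL$ is dual to the centraliser of $s_\ell$, then the decomposition matrix of $\cE(G,s)$ is the product of the decomposition matrix of $\cE(L,s_{\ell'})$ by a matrix of non-negative integers which depends only on Lusztig induction from $\bfL$.}
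\end{itemize}

\smallskip

The theorem applies to all blocks and all types, with no assumption on the centre. Its hypotheses hold as soon as $\ell>2N^2$ and $\ell$ divides neither $q$ nor the order of $\phi$. The proof constructs a module affording the character in (a). It also covers small primes in many cases, for instance every odd unitary prime in types $B$ and $C$ when $\Phi_d(q)_\ell$ is large. There it relates the unipotent decomposition matrices of consecutive weights (Theorem~\ref{thm:BC}).

\smallskip

The result is a system of inequalities. It does not by itself determine the decomposition matrices, and the bound $2N^2$ is not meant to be optimal. Some lower bound on $\Phi_d(q)_\ell$ is necessary, see Example~\ref{ex:small}. Eteve \cite{Et26} compares the decomposition matrices of a fixed group for different $q$ and $\ell$, whereas we compare different groups for fixed $q$ and $\ell$.

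\smallskip

The proof has two steps:
\begin{itemize}
\item[(1)] We exhibit a central element of the group algebra of $L$ which kills the cohomology of the Deligne--Lusztig variety outside the middle degree. This is a quantitative form of the argument of Deligne--Lusztig \cite[\S9]{DeLu76} and Bonnaf\'e--Rouquier \cite{BR03}, who treat the case where that element is invertible. It rests on the theorem of Eteve \cite{Et24b} and Zhu \cite{Zhu25} that tilting sheaves give projective modules.
\item[(2)] We twist a simple module of $L$ by a family of linear characters over $\bbk[x]/(x^e)$. The central element then acts by a low power of $x$, and a count of elementary divisors shows that the Euler characteristic has the sign of the middle degree.
\end{itemize}
Treating the group algebra of a large $\ell$-torus as a polynomial ring is in the spirit of Rouquier's degeneration method \cite{Ro22}.

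\section{Lusztig induction and monodromic sheaves}

\subsection{Finite reductive groups}

\subsubsection{Characters}
We put $\bbK=\overline{\bbQ}_\ell$, $\bbO=\overline{\bbZ}_\ell$ and $\bbk=\overline{\bbF}_\ell$. For a finite group $H$, the sets of irreducible ordinary and Brauer characters are $\Irr H$ and $\IBr H$. A \emph{Brauer character} is the character of a $\bbk H$-module. A \emph{projective character} is a sum of characters $\Psi_\varphi$ of projective covers, with $\varphi\in\IBr H$. The zero character is allowed in both cases. We write $\overline\chi$ for the restriction of a class function $\chi$ to the $\ell$-regular elements.

\subsubsection{Lusztig induction}\label{sssec:levi}
Let $\bfG$ be a connected reductive group with a Frobenius endomorphism $F$ defining an $\bbF_q$-structure, and let $G=\bfG^F$. Fix an $F$-stable Borel subgroup $\bfB=\bfT\bfU$ with $\bfT$ an $F$-stable maximal torus. We denote by $\Phi$, $W$, $S$ and $l$ the root system, the Weyl group, the simple reflections and the length function. On $X:=X_*(\bfT)$ the map $F$ acts as $q\phi$, with $\phi$ of finite order. For $I\subseteq S$ we have the standard parabolic subgroup $\bfP_I=\bfL_I\bfU_I$, with Weyl group $W_I$ and root system $\Phi_I$.

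\smallskip

An $F$-stable Levi subgroup $\bfL$, together with a parabolic subgroup having it as a Levi complement, is described by a pair $(I,w)$, where $w$ has minimal length in $W_Iw$ and $wF(I)w^{-1}=I$. We identify $(\bfL,F)$ with $(\bfL_I,F')$, where $F'=\mathrm{ad}(\dot w)\circ F$, and we put $L=\bfL_I^{F'}$. The variety
$$\bfY=\{g\bfU_I\in\bfG/\bfU_I\mid g^{-1}F(g)\in\bfU_I\,\dot w\,F(\bfU_I)\}$$
has dimension $r:=l(w)\leq N$, and $(-1)^r=\varepsilon_\bfG\varepsilon_\bfL$. The groups $G$ and $L$ act on it from the left and from the right. For $I=\emptyset$ we write $\bfY(w)$.

The complex of bimodules $\RG(\bfY,\bbO)$ is perfect over $\bbO G$ and over $\bbO L$. Tensoring with it defines Lusztig induction $R_L^G$ on virtual ordinary characters and on virtual Brauer characters, and $R_L^G(\overline\chi)=\overline{R_L^G(\chi)}$. The adjoint ${}^*R_L^G$ preserves virtual projective characters. All statements below hold for every choice of parabolic subgroup.

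\subsubsection{Geometric conjugacy}\label{sssec:geom}
Fix a generator of the tame fundamental group of $\mathbb{G}_m$. It gives surjections $X\to\bfT^{yF}$ with kernel $(yF-1)X$, for $y\in W$. Characters of $\bfT^{yF}$ thus become elements of $\Hom(X,\bbK^\times)$. By \cite[\S5, \S6, 7.7]{DeLu76}, each $\chi\in\Irr G$ occurs in the $\theta$-isotypic part of $H^*_c(\bfY(y),\bbK)$ for some $(y,\theta)$, and all such $\theta$ lie in a single $W$-orbit. We denote this orbit by $s_\chi$. An element $f=\sum a_\lambda e^\lambda$ of $\bbO[X]^W$ has a well-defined value $f(s_\chi)\in\bbO$.

The same applies to $L$, with $W_I$-orbits. The finite torus $\bar L:=(\bfL_I/[\bfL_I,\bfL_I])^{F'}$ is a quotient of $L$, and there is a $W_I$-invariant surjection $\vartheta:X\to\bar L$. For $\chi\in\Irr L$ and $\theta\in\Irr\bar L$ we have
\begin{equation}\label{eq:twist}
s_{\chi\theta}=s_\chi\cdot(\theta\circ\vartheta).
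\end{equation}

\subsubsection{Generic quotients}
Let $e>1$ be a power of $\ell$. A \emph{generic quotient of exponent $e$} for $\bfL$ is a surjection $\bar L\to Z\cong(\bbZ/e)^n$, for some $n\geq0$, such that the image of $\vartheta(\alpha^\vee)$ lies outside $\ell Z$ for every $\alpha\in\Phi\smallsetminus\Phi_I$.

From now on $d$ is the order of $q$ in $\bbF_\ell^\times$. Recall that $\bfL$ is \emph{$d$-split} if it is the centraliser of a $\Phi_d$-torus.

\begin{lemma}\label{lem:generic}
If $\ell\nmid|W\langle\phi\rangle|$, then every $d$-split Levi subgroup has a generic quotient of exponent $\Phi_d(q)_\ell$.
\end{lemma}

\begin{proof}
Let $\zeta\in\bbZ_\ell^\times$ be the root of unity of order $d$ with $q\zeta\equiv1\bmod\ell$. Then $q\zeta-1$ and $\Phi_d(q)$ have the same $\ell$-part. Since $W_I\langle w\phi\rangle$ is an $\ell'$-group, the submodule $E$ of $X\otimes\bbZ_\ell$ on which $W_I$ acts trivially and $w\phi$ acts by $\zeta$ is canonically a direct summand. The group $Z:=E/(q\zeta-1)E$ is therefore a quotient of $\bar L$ of the required shape.

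Let $E^*\subseteq\Hom(X,\bbZ_\ell)$ be the summand dual to $E$. As $\bfL$ is $d$-split, the only coroots vanishing on $E^*$ are those of $\Phi_I$. Suppose that $\alpha^\vee$ maps into $\ell Z$, that is, vanishes on $E^*$ modulo $\ell$. The pointwise stabiliser $W'$ of $E^*/\ell E^*$ in $W$ contains $W_I$ and the reflection $s_\alpha$, and it is normalised by $w\phi$. Averaging over $W'$ thus maps $E^*$ to itself. This map is the identity modulo $\ell$, so it is onto. Hence $W'$ fixes $E^*$, so $\alpha^\vee$ vanishes on $E^*$ and $\alpha\in\Phi_I$.
\end{proof}

\subsection{The monodromic Hecke category}\label{ssec:hecke}
We recall what we need about free-monodromic sheaves. They were introduced in \cite{BY13} and studied with modular coefficients in \cite{BeRi22}. The version with integral coefficients and arbitrary monodromy is developed in \cite{Et24a}, see also \cite[\S2]{Et24b}.

\subsubsection{Standard, costandard and tilting objects}
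Let $\Lambda$ be $\bbO$ or $\bbk$. Choose $m$ such that $q^m-1$ kills all the groups $\bfT^{yF}$. Let $\mathfrak c$ be the finite set of characters $X\to\bbk^\times$ of order dividing $q^m-1$, and let $R$ be the product of the completions of $\Lambda[X]$ at the elements of $\mathfrak c$. It is a finite product of domains.

Let $(\cH_\bfG,*)$ be the monoidal category of free-monodromic complexes of $\Lambda$-sheaves on $\bfU\backslash\bfG/\bfU$ with monodromies in $\mathfrak c$. For $y\in W$ we denote by $\Delta_y$ and $\nabla_y$ the standard and costandard objects, summed over $\mathfrak c$. An object is \emph{tilting} if it has both a $\Delta$-filtration and a $\nabla$-filtration. The following properties are standard.
\begin{itemize}
\item[(H1)] The ring $\Lambda[X]$ acts functorially on each object by left and by right monodromy. On $K*K'$, the right monodromy of $K$ and the left monodromy of $K'$ give the same action. On $\Delta_y$ and $\nabla_y$, the left action of $e^{y\lambda}$ is the right action of $e^\lambda$.
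\item[(H2)] The space $\Hom(\Delta_y,\nabla_{y'}[i])$ is free of rank one over $R$ if $y=y'$ and $i=0$, and is zero otherwise.
\item[(H3)] If $l(yy')=l(y)+l(y')$, then $\Delta_y*\Delta_{y'}\cong\Delta_{yy'}$ and $\nabla_y*\nabla_{y'}\cong\nabla_{yy'}$.
\item[(H4)] Let $s\in S$ have coroot $\alpha^\vee$. The cone of the natural map $\Delta_s\to\nabla_s$ is supported on $\bfB$. Up to a shift it is the local system with stalk $R/(e^{\alpha^\vee}-1)$, the local monodromy around the divisor $\bfB$ being $\alpha^\vee$.
\item[(H5)] For each $y$ there is a tilting object $\cT_y$, defined over $\bbO$, with maps $\Delta_y\hookrightarrow\cT_y\twoheadrightarrow\nabla_y$. The cokernel of the first map is filtered by summands of the $\Delta_{y'}$ with $y'<y$, and the kernel of the second by summands of the $\nabla_{y'}$ with $y'<y$.
\end{itemize}
Pulling back to $\bfP_I$ and extending by zero embeds $\cH_{\bfL_I}$ in $\cH_\bfG$, compatibly with all of these structures.

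\subsubsection{The character functor}
Let $\mathcal L(g)=g^{-1}F(g)$ be the Lang map. The functor $\ch_G:\cH_\bfG\to D(\Lambda G)$ is $K\mapsto\RG(\bfG,\mathcal L^*K)$, shifted so that
\begin{equation}\label{eq:chdelta}
\ch_G(\Delta_y)\cong\RG(\bfY(y),\Lambda)[l(y)].
\end{equation}
Under \eqref{eq:chdelta} the left monodromy acts through $X\to\bfT^{yF}$. The functor factors through push-forward to the quotient of $\bfU\backslash\bfG/\bfU$ by $F$-twisted conjugation under $\bfT$. Consequently the left action of $e^\lambda$ and the right action of $e^{F\lambda}$ agree on $\ch_G(K)$. We shall use the following result.

\begin{theorem}[Eteve \cite{Et24b}, Zhu \cite{Zhu25}]\label{thm:EZ}
If $K$ is tilting, then $\ch_G(K)$ is a finitely generated projective $\Lambda G$-module placed in degree $0$. The module $\bigoplus_y\ch_G(\cT_y)$ is a projective generator.
\end{theorem}

By (H5) and induction on the Bruhat order, it follows that
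\begin{equation}\label{eq:amplitude}
\ch_G(\Delta_y)\in D^{\geq0}(\Lambda G)\qquad\text{and}\qquad\ch_G(\nabla_y)\in D^{\leq0}(\Lambda G).
\end{equation}

\subsection{Central elements}
For unipotent blocks of groups with connected centre, an action of the $W$-invariants as below is constructed in \cite{Et26} by means of categorical traces. We give a direct proof of the form we need.

\begin{prop}\label{prop:centre}
Let $f\in\bbO[X]^W$ and let $K\in\cH_\bfG$ be tilting over $\bbO$.
\begin{itemize}
\item[(i)] The left and right actions of $f$ on $K$ coincide.
\item[(ii)] The central element $z_f$ of $\bbK G$ which acts by $f(s_\chi)$ on each $\chi\in\Irr G$ lies in $\bbO G$. It acts on $\ch_G(K)$ as the monodromy of $f$.
\end{itemize}
\end{prop}

\begin{proof}
(i) We may assume that the right action on $K$ factors through one factor $R_0$ of $R$. By (H2), $\End(K)$ has a filtration with one subquotient for each $y\in W$. That subquotient is free over $R_0$ for the right action, and on it the left action is the right action twisted by $y$. Distinct elements of $W$ give distinct characters of $X$ with values in $\mathrm{Frac}\,R_0$, so the filtration splits over $\mathrm{Frac}\,R_0$. The two actions of $f$ therefore agree on $\End(K)\otimes\mathrm{Frac}\,R_0$. They agree on $\End(K)$ because it is torsion-free.

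\smallskip

(ii) By (i), the elements $f$ and $F(f)$ have the same action on $\ch_G(K)$. Thus $\bbK[X]^W$ acts on $\bbK\otimes\ch_G(K)$ through the ring of the fixed point scheme of $F$ on $\Hom(X,\bbK^\times)/W$. We claim that this finite scheme is reduced. Let $s$ represent one of its points, and choose $j\geq1$ such that $F^j=q^j$ on $X$ and $s^{q^j}=s$. The logarithm identifies the completed local ring of the quotient at $s$ with a ring of invariant power series, on which $F^j$ multiplies the terms of degree $i$ by $q^{ij}$. Hence $F^j-1$ is bijective on the maximal ideal, and the claim follows.

So $\bbK\otimes\ch_G(K)$ is a semisimple $\bbK[X]^W$-module. Suppose that $\chi$ occurs in the eigenspace attached to an orbit $s$. Using a $\Delta$-filtration of $K$ and \eqref{eq:chdelta}, we see that $\chi$ occurs in the $\theta$-isotypic part of some $H_c^*(\bfY(y),\bbK)$ with $\theta\in s$. Therefore $s=s_\chi$, and $f$ acts as $z_f$. In particular $z_f$ stabilises the lattice $\bigoplus_y\ch_G(\cT_y)$. This lattice is a projective generator by Theorem~\ref{thm:EZ}, so $z_f\in\bbO G$.
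\end{proof}

We apply this to $(\bfL_I,F')$, for which $\bfB\cap\bfL_I$ and $\bfT$ are stable. The next lemma describes the effect of twisting by linear characters.

\begin{lemma}\label{lem:twist}
Let $A$ be a commutative $\bbk$-algebra and let $\eta:\bar L\to A^\times$ be a homomorphism. Let $M$ be a simple $\bbk L$-module, and let $M_\eta$ be $M\otimes_\bbk A$ with $g\in L$ acting by $g\otimes\eta(g)$. There is a character $\bar s:X\to\bbk^\times$ such that, for every $f=\sum a_\lambda e^\lambda$ in $\bbO[X]^{W_I}$, the element $z_f$ acts on $M_\eta$ as multiplication by
$$\sum_\lambda a_\lambda\,\bar s(\lambda)\,\eta(\vartheta(\lambda))\in A.$$
\end{lemma}

\begin{proof}
Write $f=\sum_{t\in\bar L}f_t$, where $f_t$ collects the terms with $\vartheta(\lambda)=t$. Each $f_t$ is $W_I$-invariant. The map $\bbO L\to\bbO L\otimes\bbO\bar L$ given by $g\mapsto g\otimes\bar g$ sends $z_f$ to $\sum_tz_{f_t}\otimes t$. Indeed, by \eqref{eq:twist} both elements act by $f(s_{\chi\theta})$ on each irreducible representation $\chi\boxtimes\theta$ of $L\times\bar L$.

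Choose $\chi\in\Irr L$ whose reduction contains $M$, and let $\bar s$ be the reduction of an element of $s_\chi$. Then $z_{f_t}$ acts on $M$ by $f_t(\bar s)$, and the formula follows.
\end{proof}

\section{Positivity of Lusztig induction}

Throughout this section $\bfL$ is attached to a pair $(I,w)$ as in \S\ref{sssec:levi}, and $r=l(w)$. We put
$$C:=\RG(\bfY,\bbk)[r],$$
so that the middle cohomology of $\bfY$ sits in degree $0$.

\subsection{Cohomology outside the middle degree}
The set $\Phi(w)=\{\beta\in\Phi^+\mid w^{-1}\beta\in\Phi^-\}$ has $r$ elements. It is the intersection of $\Phi^+\smallsetminus\Phi_I$ with $w(\Phi^-\smallsetminus\Phi_{F(I)})$, and both of these sets are stable under $W_I$. Therefore
$$\delta:=\prod_{\beta\in\Phi(w)}\big(e^{\beta^\vee}-1\big)$$
lies in $\bbO[X]^{W_I}$, and Proposition~\ref{prop:centre} provides a central element $z_\delta$ of $\bbO L$.

\begin{lemma}\label{lem:factor}
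The left action of $\delta$ on $\Delta_w$ factors through $\nabla_w$.
\end{lemma}

\begin{proof}
Let $s$ be a simple reflection with coroot $\alpha^\vee$. By (H4), the element $e^{\alpha^\vee}-1$ acts by zero on the cone of $\Delta_s\to\nabla_s$. Hence its action on $\Delta_s$ factors through $\nabla_s$.

Now take a reduced expression $w=s_1\cdots s_r$ and convolve these factorisations. By (H3) we obtain an endomorphism of $\Delta_w$ which factors through $\nabla_w$. By (H1) it is the left action of the product of the elements $e^{s_1\cdots s_{i-1}\alpha_i^\vee}-1$, and this product is $\delta$.
\end{proof}

The following is the sheaf-theoretic form of the transitivity of Lusztig induction.

\begin{lemma}\label{lem:transitivity}
For $K\in\cH_{\bfL_I}$ with coefficients in $\bbk$ there is an isomorphism, natural in $K$,
$$C\Lotimes_{\bbk L}\ch_L(K)\cong\ch_G(K*\Delta_w).$$
\end{lemma}

\begin{proof}
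We have $\bfP_I\dot w\bfB=\bfU_I\bfL_I\dot wF(\bfU_I)$. Let $\pi$ be the map from this set to $\bfL_I$ which sends $u\,h\,\dot w\,u'$ to $h$. Since $w$ is minimal in $W_Iw$, multiplication $\bfP_I\times^\bfB\bfB\dot w\bfB\to\bfP_I\dot w\bfB$ is an isomorphism. Thus $K*\Delta_w$ is a shift of the extension by zero of $\pi^*K$. It follows that, up to a shift, $\ch_G(K*\Delta_w)$ is the compactly supported cohomology of
$$\bfY'=\{g\bfU_I\mid g^{-1}F(g)\in\bfU_I\bfL_I\dot wF(\bfU_I)\}$$
with coefficients in $(\pi\circ\mathcal L)^*K$.

By Lang's theorem, the map $\bfY\times\bfL_I\to\bfY'$ given by $(g\bfU_I,h)\mapsto gh\bfU_I$ is an $L$-torsor. Its composite with $\pi\circ\mathcal L$ is $(g\bfU_I,h)\mapsto h^{-1}F'(h)$. The K\"unneth formula now gives the isomorphism up to a shift independent of $K$. Taking $K=\Delta_1$ and using \eqref{eq:chdelta} shows that this shift is zero.
\end{proof}

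\begin{prop}\label{prop:annihilator}
We have $H^i(C)=0$ for $i<0$ and for $i>r$. The element $z_\delta$ annihilates $H^i(C)$ for all $i>0$.
\end{prop}

\begin{proof}
The vanishing for $i>r$ holds because $\dim\bfY=r$. Let $K$ be the reduction to $\bbk$ of $\bigoplus_{y\in W_I}\cT_y\in\cH_{\bfL_I}$. By Theorem~\ref{thm:EZ}, $Q:=\ch_L(K)$ is a projective generator for $\bbk L$. Lemma~\ref{lem:transitivity} gives
$$H^i(C)\otimes_{\bbk L}Q\cong H^i\big(\ch_G(K*\Delta_w)\big).$$
Since $l(yw)=l(y)+l(w)$ for $y\in W_I$, the object $K*\Delta_w$ has a $\Delta$-filtration and $K*\nabla_w$ has a $\nabla$-filtration. By \eqref{eq:amplitude},
$$\ch_G(K*\Delta_w)\in D^{\geq0}\qquad\text{and}\qquad\ch_G(K*\nabla_w)\in D^{\leq0}.$$
The first assertion shows that $H^i(C)=0$ for $i<0$.

By Proposition~\ref{prop:centre}, the action of $z_\delta$ on $Q$ is induced by the monodromy of $\delta$ on $K$, which we may take on the right. By (H1) the resulting endomorphism of $K*\Delta_w$ is the left action of $\delta$ on the factor $\Delta_w$. It factors through $K*\nabla_w$ by Lemma~\ref{lem:factor}. Hence $z_\delta$ kills $H^i(C)\otimes_{\bbk L}Q$ for $i>0$. As $Q$ is a projective generator, it kills $H^i(C)$.
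\end{proof}

\subsection{Complexes over a truncated polynomial ring}
Over a discrete valuation ring, a perfect complex whose cohomology is torsion outside degree $0$ has non-negative Euler characteristic. Our ring of parameters is Artinian, so there is no generic fibre to pass to. The next lemma is a substitute.

\begin{lemma}\label{lem:divisors}
Let $A=\bbk[x]/(x^e)$ and let $v\geq0$ satisfy $2v<e$. Let $(D,\partial)$ be a bounded complex of free $A$-modules of finite rank with $D^i=0$ for $i<0$. Assume that multiplication by $x^v$ on $D$ is homotopic to a chain map which vanishes outside degree $0$. Then
$$\sum_i(-1)^i\rk D^i=\dim_\bbk\ x^vH^0(D)/x^{v+1}H^0(D).$$
\end{lemma}

\begin{proof}
For a map $u$ between free $A$-modules, let $\rho(u)$ be the number of its elementary divisors $x^j$ with $j\leq v$. This is the minimal number of generators of the image of $u$ modulo $x^{v+1}$. Over $\bbk[x]/(x^{v+1})$, neither a submodule nor a quotient needs more generators than the module itself. Therefore
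$$\rho(u+u')\leq\rho(u)+\rho(u')\qquad\text{and}\qquad\rho(uu')\leq\min(\rho(u),\rho(u')).$$

Put $\rho_i=\rho(\partial^i)$. For $i>0$ we have $x^v=\partial h+h\partial$ on $D^i$ for some homotopy $h$. Since $\rho(x^v\,\mathrm{id})=\rk D^i$, we get $\rk D^i\leq\rho_{i-1}+\rho_i$.

For the opposite inequality, choose bases in which $\partial^{i-1}$ is diagonal. There are $\rho_{i-1}$ basis vectors $b$ of $D^i$ such that $x^vb$ is a boundary. For each of them $x^v\partial^i(b)=0$, so that $\partial^i(b)\in x^{e-v}D^{i+1}\subseteq x^{v+1}D^{i+1}$. Hence $\rho_i\leq\rk D^i-\rho_{i-1}$.

We have shown that $\rk D^i=\rho_{i-1}+\rho_i$ for all $i>0$. The Euler characteristic thus telescopes to $\rk D^0-\rho_0$. Finally, diagonalising $\partial^0$ gives $H^0(D)\cong\bigoplus_{a}A/(x^{j_a})$, with one exponent $0\leq j_a\leq e$ for each basis vector of $D^0$. Exactly $\rk D^0-\rho_0$ of these exponents exceed $v$, and their number is the dimension of $x^vH^0(D)/x^{v+1}H^0(D)$.
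\end{proof}

\subsection{The positivity theorem}
Let $\bar L\to Z$ be a generic quotient of exponent $e$, and let $A=\bbk[x]/(x^e)$. For any $c_1,\ldots,c_n\in\bbk$, sending the standard generators of $Z\cong(\bbZ/e)^n$ to the elements $1+c_ix$ defines a homomorphism $\eta:\bar L\to Z\to A^\times$. For $\beta\notin\Phi_I$, the coefficient of $x$ in $\eta(\vartheta(\beta^\vee))$ is a non-zero linear form in the $c_i$. Since $\bbk$ is infinite, we can fix the $c_i$ so that
\begin{equation}\label{eq:eta}
\eta(\vartheta(\beta^\vee))\in1+xA^\times\qquad\text{for all }\beta\in\Phi\smallsetminus\Phi_I.
\end{equation}

\begin{theorem}\label{thm:positivity}
Let $\ell$ be any prime not dividing $q$. Assume that $\bfL$ has a generic quotient of exponent $e>2r^2$, and put $v=r^2$. Let $M$ be a simple $\bbk L$-module with Brauer character $\psi$, and let $H=H^0(C\Lotimes_{\bbk L}M_\eta)$. Then the $\bbk G$-module $x^vH/x^{v+1}H$ has Brauer character $(-1)^rR_L^G(\psi)$.
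\end{theorem}

\begin{proof}
Let $\varphi\in\IBr G$, and let $\iota\in\bbk G$ be a primitive idempotent such that $\bbk G\iota$ is the projective cover of $\varphi$. The multiplicity of $\varphi$ in a module $V$ is then $\dim\iota V$.

\smallskip

\noindent\textbf{Step 1.} The complex $\iota C$ of right $\bbk L$-modules is a direct summand of $C$, hence it is perfect. By Proposition~\ref{prop:annihilator} it has no cohomology in negative degrees. Since $\bbk L$ is self-injective, $\iota C$ is represented by a bounded complex $P$ of finitely generated projective modules with $P^i=0$ for $i<0$.

The truncation $\tau_{>0}P$ has at most $r$ non-zero cohomology groups, and each of them is killed by $z_\delta$. By induction along the truncation triangles, $z_\delta^r$ acts by zero on $\tau_{>0}P$ in the derived category. The triangle $H^0(P)\to P\to\tau_{>0}P$ then shows that the action of $z_\delta^r$ on $P$ factors through the inclusion $H^0(P)\to P$. Morphisms out of $P$ in the derived category are homotopy classes of chain maps. Therefore $z_\delta^r$ is homotopic on $P$ to a chain map which vanishes outside degree $0$.

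\smallskip

\noindent\textbf{Step 2.} Put $D=P\otimes_{\bbk L}M_\eta$. It is a bounded complex of free $A$-modules of finite rank, and $H^0(D)=\iota H$. By Lemma~\ref{lem:twist}, the element $z_\delta$ acts on $D$ as multiplication by
$$\prod_{\beta\in\Phi(w)}\Big(\bar s(\beta^\vee)\,\eta(\vartheta(\beta^\vee))-1\Big).$$
By \eqref{eq:eta}, each factor is a unit if $\bar s(\beta^\vee)\neq1$, and is $x$ times a unit otherwise. Thus $z_\delta^r$ acts by a divisor of $x^v$. By Step 1, multiplication by $x^v$ on $D$ is homotopic to a chain map which vanishes outside degree $0$.

\smallskip

\noindent\textbf{Step 3.} Since $M_\eta/xM_\eta=M$, the complex $D/xD$ represents $\iota C\Lotimes_{\bbk L}M$. Hence $\sum(-1)^i\rk D^i$ is the coefficient of $\varphi$ in $(-1)^rR_L^G(\psi)$. By Lemma~\ref{lem:divisors} this number equals $\dim\iota(x^vH/x^{v+1}H)$, which is the multiplicity of $\varphi$ in $x^vH/x^{v+1}H$.
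\end{proof}

We refer to the following hypotheses of the Main Theorem as $(\star)$:
\begin{equation*}\tag{$\star$}
\ell\nmid q\,|W\langle\phi\rangle|\qquad\text{and}\qquad\Phi_d(q)_\ell>2N^2.
\end{equation*}
They are inherited by all $F$-stable Levi subgroups.

\begin{corollary}\label{cor:dsplit}
Assume that $(\star)$ holds and that $\bfL$ is $d$-split, or more generally that $\bfL$ satisfies the hypothesis of Theorem~\ref{thm:positivity}. There are non-negative integers $m_{\psi\varphi}$, indexed by $\psi\in\IBr L$ and $\varphi\in\IBr G$, such that
$$\varepsilon_\bfG\varepsilon_\bfL\,R_L^G(\psi)=\sum_\varphi m_{\psi\varphi}\,\varphi\qquad\text{and}\qquad\varepsilon_\bfG\varepsilon_\bfL\,{}^*R_L^G(\Psi_\varphi)=\sum_\psi m_{\psi\varphi}\,\Psi_\psi.$$
No row of the matrix $(m_{\psi\varphi})$ is zero.
\end{corollary}

\begin{proof}
The first formula follows from Lemma~\ref{lem:generic} and Theorem~\ref{thm:positivity}, as $r\leq N$. The second follows by adjunction, because ${}^*R_L^G(\Psi_\varphi)$ is a virtual projective character. For the last assertion, note that $\varepsilon_\bfG\varepsilon_\bfL R_L^G(\psi)$ has degree $|G:L|_{p'}\,\psi(1)\neq0$, where $p$ is the characteristic of $\bbF_q$.
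\end{proof}

\begin{example}\label{ex:small}
Let $G=\mathrm{Sp}_4(q)$ with $q$ odd, let $\ell=3$, and assume that $(q+1)_3=3$. The torus $T$ of order $(q+1)^2$ is $2$-split, and $\ell\nmid|W|$. By \cite{OkWa98} there is a projective character $\Psi$ whose unipotent part is $\theta_{10}+\mathrm{St}$, where $\theta_{10}$ is the cuspidal unipotent character. The multiplicities of $\theta_{10}$ and $\mathrm{St}$ in $R_T^G(1)$ are $-2$ and $1$. Hence $\langle R_T^G(1);\Psi\rangle=-1$, while $\varepsilon_\bfG\varepsilon_\bfT=1$. So the condition on $\Phi_d(q)_\ell$ cannot be omitted.
\end{example}

\section{Applications to decomposition matrices}

\subsection{Jordan decomposition at $\ell$-elements}
Assume $(\star)$, and let $\bfG^*$ be dual to $\bfG$. Let $s=s_\ell s_{\ell'}$ be a semisimple element of $G^*$. Because $\ell\nmid|W\langle\phi\rangle|$, the centraliser $\bfL^*=C_{\bfG^*}(s_\ell)$ is connected and is a $d$-split Levi subgroup, see \cite[\S13.2]{CE04}. Let $\bfL$ be a $d$-split Levi subgroup of $\bfG$ dual to $\bfL^*$, and let $\widehat s_\ell$ be the linear character of $L$ attached to $s_\ell$. Since $C_{\bfG^*}(s)\subseteq\bfL^*$, the map
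$$\cE(L,s_{\ell'})\longrightarrow\cE(G,s),\qquad\lambda\longmapsto\rho_\lambda:=\varepsilon_\bfG\varepsilon_\bfL\,R_L^G(\widehat s_\ell\lambda)$$
is a bijection \cite[Prop.~13.30 and Thm.~13.25]{DiMi91}. We write $[\chi:\varphi]$ for decomposition numbers.

\begin{theorem}\label{thm:jordan}
For all $\lambda\in\cE(L,s_{\ell'})$ and $\varphi\in\IBr G$ we have
$$[\rho_\lambda:\varphi]=\sum_{\psi\in\IBr L}[\lambda:\psi]\,m_{\psi\varphi},$$
where the $m_{\psi\varphi}$ are the non-negative integers of Corollary~\ref{cor:dsplit}. In particular:
\begin{itemize}
\item[(i)] the reduction of $\rho_\lambda$ has at least as many composition factors as that of $\lambda$, and if the former is irreducible then so is the latter;
\item[(ii)] if $\sum a_\lambda\overline\lambda$ is a Brauer character of $L$ for some integers $a_\lambda$, then $\sum a_\lambda\overline{\rho}_\lambda$ is a Brauer character of $G$.
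\end{itemize}
\end{theorem}

\begin{proof}
The character $\widehat s_\ell$ has $\ell$-power order, so it is trivial on $\ell$-regular elements. Hence $\overline\rho_\lambda=\varepsilon_\bfG\varepsilon_\bfL R_L^G(\overline\lambda)$. Expanding $\overline\lambda$ and applying Corollary~\ref{cor:dsplit} gives the formula and (ii). Assertion (i) follows because no row of $(m_{\psi\varphi})$ is zero.
\end{proof}

This completes the proof of the Main Theorem.

\subsection{Constituents of induced Brauer characters}
We continue to assume $(\star)$. For $\bfL$ a $d$-split Levi subgroup and $\psi\in\IBr L$, there is no cancellation in $R_L^G(\psi)$, so that its constituents can be handled like those of a Harish-Chandra induced module.

Let us call $\varphi\in\IBr G$ \emph{$d$-supercuspidal} if it is not a constituent of any $R_L^G(\psi)$ with $\bfL$ a proper $d$-split Levi subgroup and $\psi\in\IBr L$.

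\begin{prop}\label{prop:series}
Let $\varphi\in\IBr G$.
\begin{itemize}
\item[(i)] There are a $d$-split Levi subgroup $\bfL$ and a $d$-supercuspidal $\psi\in\IBr L$ such that $\varphi$ is a constituent of $R_L^G(\psi)$.
\item[(ii)] The character $\varphi$ is $d$-supercuspidal if and only if every irreducible constituent of $\Psi_\varphi$ lies in a series $\cE(G,s)$ with $s_\ell$ central in $\bfG^*$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Take $\bfL$ of minimal dimension such that $\varphi$ occurs in some $R_L^G(\psi)$. Suppose that $\psi$ occurs in $R_M^L(\psi')$ for a proper $d$-split Levi subgroup $\bfM$ of $\bfL$. By transitivity and Corollary~\ref{cor:dsplit}, $\varphi$ then occurs in $R_M^G(\psi')$, which contradicts minimality.

\smallskip

(ii) If $\Psi_\varphi$ has a constituent in $\cE(G,s)$ with $s_\ell$ non-central, then $\varphi$ is not $d$-supercuspidal by Theorem~\ref{thm:jordan}.

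Conversely, suppose that $m_{\psi\varphi}>0$ for a proper $d$-split $\bfL$. Choose $\lambda\in\cE(L,t)$ whose reduction contains $\psi$. By Lemma~\ref{lem:generic}, the centre of $L^*$ contains an $\ell$-element which is not central in $\bfG^*$. Twisting $\lambda$ by the corresponding linear character if necessary, we may assume that $t_\ell$ is not central in $\bfG^*$. By Corollary~\ref{cor:dsplit},
$$\varepsilon_\bfG\varepsilon_\bfL\,\big\langle R_L^G(\lambda);\Psi_\varphi\big\rangle\geq[\lambda:\psi]\,m_{\psi\varphi}>0.$$
All constituents of $R_L^G(\lambda)$ lie in $\cE(G,t)$, so $\Psi_\varphi$ has a constituent in that series.
\end{proof}

Positivity also produces cuspidal simple modules from cuspidal modules which need not lift to characteristic zero.

\begin{prop}\label{prop:cuspidal}
Assume that $q>2$. Let $\bfL$ be a $d$-split Levi subgroup contained in no proper split Levi subgroup of $\bfG$. If $\psi\in\IBr L$ is cuspidal, then every constituent of $R_L^G(\psi)$ is cuspidal.
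\end{prop}

\begin{proof}
Let $\bfM$ be a proper split Levi subgroup. The Mackey formula holds for $q>2$ by \cite{BoMi11}. It writes ${}^*R_M^GR_L^G(\psi)$ as a sum of terms, each of which involves the Harish-Chandra restriction of a conjugate of $\psi$ to a proper Levi subgroup. Hence ${}^*R_M^GR_L^G(\psi)=0$. Now ${}^*R_M^G$ is exact and $\pm R_L^G(\psi)$ is the character of a module, so ${}^*R_M^G$ kills each constituent.
\end{proof}

\subsection{Types $B$ and $C$ at unitary primes}
Let $G_m$ be $\mathrm{Sp}_{2m}(q)$ or $\mathrm{SO}_{2m+1}(q)$. Let $\ell$ be odd, and assume that $q$ has even order $d=2n$ modulo $\ell$. We now allow $\ell$ to divide $|W|$. The groups
\begin{equation}\label{eq:leviBC}
L=\mathrm{GU}_{k_1}(q^n)\times\cdots\times\mathrm{GU}_{k_t}(q^n)\times G_{m'},\qquad m=m'+n(k_1+\cdots+k_t),
\end{equation}
come from $d$-split Levi subgroups of $\bfG$.

The unipotent characters of $G_m$ form a basic set of the unipotent blocks \cite{GeHi91,Ge93}, and we denote by $D_m$ their square decomposition matrix. Let $H_m$ be the matrix of Lusztig induction from $\mathrm{GU}_1(q^n)\times G_{m-n}$ to $G_m$ on unipotent characters, with rows indexed by the characters of the smaller group. It is given by the signed addition of $n$-co-hooks to symbols \cite[(3.2)]{FoSr86}.

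\begin{theorem}\label{thm:BC}
Assume that $\Phi_{2n}(q)_\ell>2m^4$. Then the conclusion of Corollary~\ref{cor:dsplit} holds for every $L$ as in \eqref{eq:leviBC}. In particular, if $m\geq n$, the matrix
$$(-1)^n\,D_{m-n}^{-1}\,H_m\,D_m$$
has non-negative entries.
\end{theorem}

\begin{proof}
Put $e=(q^n+1)_\ell=\Phi_{2n}(q)_\ell$. The determinants of the unitary factors give a surjection $\bar L\to Z=(\bbZ/e)^t$. We check that it is generic.

The lattice $X=\bbZ^m$ has a basis consisting of $m'$ vectors attached to $G_{m'}$ and of vectors $\epsilon_{i,a,j}$ with $1\leq i\leq t$, $1\leq a\leq k_i$ and $0\leq j<n$. The former map to $0$ in $Z$. For suitable generators $z_i$ of $Z$, the vector $\epsilon_{i,a,j}$ maps to $q^jz_i$. Every coroot is either $\pm1$ or $\pm2$ times a basis vector, or a signed sum of two basis vectors. As $\ell$ is odd and $q$ has order $2n$, the integer $q^j\pm q^{j'}$ with $0\leq j,j'<n$ is divisible by $\ell$ only when $j=j'$ and the sign is negative. So the coroots mapping into $\ell Z$ are those of $G_{m'}$ and the differences $\epsilon_{i,a,j}-\epsilon_{i,b,j}$. These are exactly the coroots of $\bfL$.

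Since $r\leq N=m^2$, Theorem~\ref{thm:positivity} applies. For $L=\mathrm{GU}_1(q^n)\times G_{m-n}$ we have $\varepsilon_\bfG\varepsilon_\bfL=(-1)^n$. The first formula of Corollary~\ref{cor:dsplit}, restricted to the unipotent blocks, then reads $(-1)^nH_mD_m=D_{m-n}\,(m_{\psi\varphi})$.
\end{proof}

Ordinary characters only give the weaker statement that $(-1)^nH_mD_m$ is non-negative. Theorem~\ref{thm:BC} says that removing an $n$-co-hook, with signs, from a column of $D_m$ yields a non-negative combination of \emph{columns} of $D_{m-n}$. For $q$ odd, the matrix of \cite{DuNo21} therefore constrains the principal $\Phi_{2n}$-block of $G_{nk}$ for every $k\geq2$. Taking $L=\mathrm{GU}_k(q^n)$ shows that the same is true of the matrices of unitary groups computed in \cite{DuMa15}.

\begin{example}
Let $q$ be odd, let $n\geq3$ and $m=nk$, and keep the hypothesis of Theorem~\ref{thm:BC}. Let $T$ be a torus of $G_m$ of order $(q^n+1)^k$. The cuspidal characters $\pm R_T^{G_m}(\theta)$, with $\theta$ an $\ell$-character in general position, all have the same reduction $\sigma$ modulo $\ell$.

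For $k=1$ they are the exceptional characters of a Brauer tree. By \cite{FoSr90} this tree is a line on which the exceptional vertex separates the principal series from the $B_2$-series. The two edges $\psi'$ and $\psi''$ at that vertex are the alternating sums of the characters on the two branches. For general $k$, take $L=\mathrm{GU}_1(q^n)^{k-1}\times G_n$. By transitivity,
$$\sigma=(-1)^{n(k-1)}R_L^{G_m}(\psi')+(-1)^{n(k-1)}R_L^{G_m}(\psi''),$$
and by Theorem~\ref{thm:BC} both terms are non-zero Brauer characters. Thus $\sigma$ is reducible for every $k$, and it splits into two explicit pieces.

For $k=2$, the four cuspidal columns computed in \cite{DuNo21} show that $\sigma$ has exactly two constituents, labeled by $[.1^{2n}]$ and $[1^{2n}.]$. The two terms are then irreducible. We do not know whether they are irreducible for all $k$.
\end{example}

\end{document}
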